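\documentclass[12pt,centertags,oneside]{amsart}
\usepackage{amssymb}
\usepackage[a4paper,width=16.2cm,top=3cm,bottom=3cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\sO}{\mathcal O}
\newcommand{\sB}{\mathcal B}
\newcommand{\sC}{\mathcal C}
\newcommand{\sF}{\mathcal F}
\newcommand{\sN}{\mathcal N}
\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\ep}{\epsilon}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Bir}{Bir}
\DeclareMathOperator{\Amp}{Amp}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\ch}{ch}

\title[Finitely presented automorphism groups]{The discrete automorphism group of a Calabi--Yau manifold is finitely presented}
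\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A blow-up of a K3 surface can have a discrete automorphism group which is not finitely generated. We show that this never happens for a smooth complex projective variety $X$ with numerically trivial canonical class: in every dimension, $\Aut(X)/\Aut^0(X)$ is finitely presented. This is predicted by the Morrison--Kawamata cone conjecture, which we do not assume.
\end{abstract}
\maketitle

\section{Introduction}

We work over $\C$. A \emph{Calabi--Yau manifold} is a smooth projective variety $X$ with $K_X\equiv0$; no condition is put on $\pi_1(X)$ or on the Hodge numbers. Our main result is Theorem \ref{main}. Theorems \ref{sections} and \ref{structure} are the two main steps of its proof.

\begin{theorem}\label{main}
Let $X$ be a Calabi--Yau manifold of any dimension. Then $\Aut(X)/\Aut^0(X)$ is finitely presented. More generally, so is the stabilizer in this group of any semiample divisor class.
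\end{theorem}

For a nef and big class $A$ on an $n$-dimensional variety and a divisor class $v$, put
$$\deg_Av=\frac{v\cdot A^{n-1}}{A^n},\qquad \|v\|_A^2=2(\deg_Av)^2-\frac{v^2\cdot A^{n-2}}{A^n}.$$
By the Hodge index theorem $\|\cdot\|_A$ is a seminorm. It is a norm if $A$ is ample.

\begin{theorem}\label{sections}
For $n\ge2$ and $r\ge1$ there is a constant $C(n,r)$ with the following property. Let $A$ be a nef and big real class on a smooth projective $n$-fold $Y$, and let $E$ be a vector bundle of rank $r$. Assume that the Harder--Narasimhan slopes of $E$ for $\deg_A$ lie in $(-\delta,\delta)$, and that
$$\|c_1(E)\|_A<\delta,\qquad \ch_2(E)\cdot A^{n-2}>-\delta^2A^n.$$
Then there is an effective $\Q$-divisor $D$ with $\deg_AD\le C(n,r)\delta$ such that $S^kE(kD)$ and $S^kE^*(kD)$ are generically generated by global sections for all sufficiently divisible $k$.
\end{theorem}

An \emph{expanding class} of an automorphism $g$ is a nonzero nef class $\theta$ with $g\theta=\lambda\theta$ and $\lambda>1$. Let $\nu=\nu(\theta)$ be its numerical dimension. Let $\Xi(g,\theta)$ be the set of $g$-periodic prime divisors $E$ with $E\cdot\theta^\nu\equiv0$. On a Calabi--Yau manifold $X$ this set can be contracted by a birational map $\pi:X\dashrightarrow X_0$ (Lemma \ref{null}). The variety $X_0$ has a quasi-\'etale Galois cover $T\times\prod Z_i$, with $T$ abelian and each $Z_i$ irreducible Calabi--Yau or symplectic (Theorem \ref{BB}). The class $\pi_*\theta$ has a component on each factor.

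\begin{theorem}\label{structure}
Let $Z$ be the product of the $Z_i$ on which $\pi_*\theta$ has a nonzero component. Assume that the component on $T$ is zero and that the Galois group permutes the factors of $Z$ transitively. Then $2\nu(\theta)\ge\dim Z$.
\end{theorem}

\begin{remark}
\begin{enumerate}
\item The proof shows that a subgroup of finite index in $\Aut(X)/\Aut^0(X)$ is built by extensions from four kinds of groups: finite groups, polycyclic groups, geometrically finite groups of real rank one, and groups of polyhedral type coming from abelian varieties.
\item We do not prove the cone conjecture. We also leave open the finite generation problem in higher dimension over $\overline{\mathbb F}_p$ (see \cite{DO19, Og20}).
\item Three of our inputs are recent preprints: the existence of good minimal models \cite{OAI26, HJL26}, the jet estimate \cite[Theorem 4.3]{HJL26}, and the finiteness theorems of \cite{Se26}. They are stated in Section \ref{s2} in the form we use.
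\end{enumerate}
\end{remark}

Lesieutre \cite{Le18} found the first projective variety with discrete and non-finitely generated automorphism group. Dinh and Oguiso \cite{DO19} found a surface. Oguiso \cite{Og20} treated odd characteristic, and a rational surface is given in \cite{DOYZ26}. The examples of \cite{DO19, Og20} are blow-ups of K3 surfaces, whose own automorphism groups are finitely generated (Sterk \cite{St85} over $\C$). Theorem \ref{main} extends Sterk's theorem to all dimensions. It was known for abelian varieties, for hyperk\"ahler manifolds \cite{CF19}, in Picard number two \cite{Og14, LP13}, and wherever the cone conjecture is known. Xu \cite{Xu26} proves the cone conjecture for rationally connected pairs. The closest general result is due to Serebrennikov \cite{Se26}: polarizations of given degree form finitely many orbits. Our task is to produce enough divisors of bounded volume to apply it.

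Several ideas come from elsewhere. The comparison of jets on a variety and on a bundle over its square, in Proposition \ref{gap}, is the mechanism of the nonvanishing theorem of \cite{OAI26}, as simplified in \cite{HJL26}. Lemma \ref{width} rests on \cite{EKL95, AI20} and is close in spirit to \cite{FL25}. Section \ref{s3} combines an Enriques--Severi argument with the twisted vector fields of Clemens, Ein and Voisin \cite{Vo96}. For surfaces, a statement like Lemma \ref{good} is due to Cantat and Dujardin \cite{CD24}. Automorphisms are also produced from a finiteness statement in \cite[Lemma 2.7]{Xu26}.

We prove Theorem \ref{sections} in Section \ref{s3}, Theorem \ref{structure} in Section \ref{s4} and Theorem \ref{main} in Section \ref{s5}.

Throughout, $x\le y$ means that $y-x$ is pseudo-effective. A class is \emph{effective} if it contains an effective $\R$-divisor, and \emph{movable} if it lies in the closed movable cone. Projective bundles parametrize quotients, and $\xi$ is the tautological class. The letter $C$ denotes a positive constant which may change from line to line. We write $\asymp$ for equality up to such constants.

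\section{Preliminaries}\label{s2}

In this section, we collect the results that we quote. We use the following standard facts on a smooth projective $n$-fold (see \cite{La04, Na04}).

If $A$ is nef and big, Siu's inequality and the Khovanskii--Teissier inequality give
\begin{equation}\label{siu}
x\le n\deg_A(x)A\ \ (x\text{ movable}),\qquad \vol(x)\le(\deg_Ax)^nA^n\ \ (x\text{ big}).
\end{equation}

A pseudo-effective class has a divisorial Zariski decomposition with movable positive part. The coefficients $\sigma_E$ of the negative part are lower semicontinuous. A set of prime divisors is \emph{exceptional} if all positive combinations of its members have positive part zero. Such a set is finite, and its members are determined by their classes.

For slopes with respect to a movable curve class, $\mu_{\max}$ is additive on tensor products \cite{GKP16a}. On a variety with canonical singularities and $K\equiv0$, every subsheaf $\mathcal G$ of a tensor bundle of $\Omega^1$ has $-\det\mathcal G$ pseudo-effective \cite{CP19}. Here Weil divisors are read on a small $\Q$-factorialization.

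\begin{lemma}[cf.\ \cite{DS04}]\label{DS}
If nonzero nef classes $x,y$ are eigenvectors of an automorphism with different eigenvalues, then $x^{\nu(x)}y^{\nu(y)}\not\equiv0$.
\end{lemma}
\begin{proof}
Otherwise there are $i,j$ such that $x^{i+1}y^j$ and $x^iy^{j+1}$ are nonzero and $x^{i+1}y^{j+1}\equiv0$. By the Hodge index theorem the first two are proportional, as functionals on products of divisors. But their eigenvalues differ.
\end{proof}

In the next three theorems $X$ is a Calabi--Yau manifold. The first follows from the existence of good minimal models \cite{OAI26}, \cite[Theorem 1.1]{HJL26} and the geography of models \cite{CS11}.

\begin{theorem}\label{mmp}
\begin{enumerate}
\item An exceptional set of prime divisors is exactly the set of divisors contracted by some birational contraction $X\dashrightarrow X_0$, where $X_0$ is $\Q$-factorial and canonical with $K_{X_0}\equiv0$.
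\item Let $\Sigma\subset N^1(X)$ be a rational polyhedral cone of effective classes. Its nef classes form a rational polyhedral cone generated by semiample classes. It meets only finitely many of the cones $\varphi\Amp(X)$, $\varphi\in\Bir(X)$.
\end{enumerate}
\end{theorem}

\begin{theorem}\label{fin}
Fix $v>0$. Let $D$ run through the big integral classes on $X$ with $\vol(D)\le v$. The ample models $X\dashrightarrow X_D$, together with the class of the image of $D$, form finitely many $\Bir(X)$-orbits.
\end{theorem}

Indeed, these polarized varieties form a bounded family by \cite{Bi23}. By \cite[Theorems A and B]{Se26}, proved there for klt Calabi--Yau pairs, they fall into finitely many isomorphism classes.

\begin{theorem}[\cite{HP19, GGK19}]\label{BB}
A variety $X_0$ as in Theorem \ref{mmp} has a quasi-\'etale Galois cover $T\times\prod Z_i\to X_0$ with the following properties. The variety $T$ is abelian, and the Ricci-flat metrics on $(Z_i)_{\rm reg}$ have holonomy $SU(n_i)$ or $Sp(n_i/2)$, where $n_i=\dim Z_i\ge2$. Holomorphic tensors on the smooth locus are parallel.
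\end{theorem}

We write $\Gamma$ for the Galois group. It preserves $T$ and permutes the $Z_i$. A subgroup of finite index of the pseudo-automorphisms of $X_0$ lifts to the cover and acts factor by factor. As $q(Z_i)=0$, divisor classes on the cover are sums of classes on the factors.

\begin{theorem}[{\cite[Theorem 4.3]{HJL26}}]\label{jets}
Let $W$ be smooth projective of dimension $e\ge2$, let $L$ be a $\Q$-divisor, $S$ a divisor and $q$ a positive integer. On $\PP(\sO(S_1)\oplus\sO(S_2))\to W\times W$ put $M=L_1+L_2+q\xi$, where the indices denote the two pullbacks. If $|kM|$ generates $l$-jets at a general point, then for $t=l/((e+2)k)$ and every $x\in W$ there is $D\in|2L+qS+tK_W|_\Q$ with $\mult_xD\ge t$.
\end{theorem}

\begin{theorem}[{\cite[Section 4]{Lo14}}]\label{loo}
Let $G\subset GL_r(\Z)$ preserve an open convex cone $\sC\subset\R^r$ containing no line. Assume that the $G$-translates of a rational polyhedral cone in $\overline{\sC}$ cover the rational points of $\sC$. Then $G$ is of polyhedral type, and hence finitely presented.
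\end{theorem}

By Dickson's lemma, the assumption gives finitely many orbits of extreme points of the convex hull of $\sC\cap\Z^r$. This is one of Looijenga's equivalent definitions of polyhedral type.

\section{Proof of Theorem \ref{sections}}\label{s3}

In this section, constants depend only on $n$ and $r$. After perturbing and rescaling $A$, we may assume that $A$ is an ample $\Q$-divisor and $\delta=1$. We omit the subscript $A$. Put $R_k=\operatorname{rk}S^kE$.

We say that $D$ \emph{generates} if $S^kE(kD)$ and $S^kE^*(kD)$ are generically generated for sufficiently divisible $k$. We say that $D$ \emph{almost generates} if their sections span subsheaves of rank at least $(1-2^{-r-1})R_k$.

\begin{lemma}\label{contract}
\begin{enumerate}
\item If $D$ almost generates, then $3D+A$ generates.
\item Suppose that $D$ generates. Then there is an effective $\Q$-divisor $N_1$, numerically a combination of $D$ and $c_1(E)$ with bounded coefficients, with the following property. Over each point of codimension one, and for sufficiently divisible $k$, the ideal $\sO(-kN_1)$ lies in the integral closure of the base ideal of $|k(\xi+3D)|$, both on $\PP(E)$ and on $\PP(E^*)$.
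\end{enumerate}
\end{lemma}

\begin{proof}
Fix a sufficiently divisible $m$. Sections $F$ of $S^{2m}E^*(2mD)$ and $h$ of $S^mE(mD)$ contract to a section of $S^mE^*(3mD)$. Its value at a vector $v$ of $E$ is $\langle F,v^mh\rangle$.

(1) Suppose that all these sections vanish at a vector $v\ne0$ of the geometric generic fibre. Then the $F$ and the $v^mh$ span orthogonal subspaces whose dimensions add up to more than $R_{2m}$, which is absurd. So on the generic fibre the symmetric algebra is finite over the subalgebra generated by these sections. Finitely many module generators become global sections after twisting by a fixed multiple of $A$. This proves (1), the case of $E$ being symmetric.

(2) Choose generic bases consisting of sections $h$ and of sections $F$. Let $\Delta_1,\Delta_2$ be the divisors of their determinants. Let $R$ be a discrete valuation ring dominating a point of codimension one, and let $d_1,d_2$ be the valuations of $\Delta_1,\Delta_2$. Suppose that all sections of $S^mE^*(3mD)$ have valuation greater than $e$ at a primitive vector $v\in E\otimes R$.

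The lattice spanned by the $h$ has at most $2d_1/e$ elementary divisors greater than $e/2$. The lattice spanned by the $F$ has at most $2d_2/e$. Take bases adapted to the elementary divisors, discard these vectors, multiply the first basis by $v^m$ and reduce modulo the maximal ideal. We get two orthogonal subspaces. Hence
$$(R_m-2d_1/e)+(R_{2m}-2d_2/e)\le R_{2m},$$
that is, $e\le2(d_1+d_2)/R_m$. By the valuative criterion, $2(\Delta_1+\Delta_2)/(mR_m)$ works for $\PP(E^*)$. Add the analogous divisor for $\PP(E)$.
\end{proof}

Fix a very ample multiple $A_0$ of $A$ and a large multiple $B=bA$ of $A_0$. By the Mehta--Ramanathan theorem, $E$ has slopes in $(-1,1)$ on a general curve $\ell$ cut out by $n-1$ members of $|B|$. Here degrees on $\ell$ are divided by $A\cdot\ell$. Let $\mathcal S\subset Y\times H^0(B)^{n-2}$ be the universal complete intersection surface, and let $S$ be its generic fibre. The projection $\mathcal S\to Y$ is a vector bundle. So every line bundle on $S$ comes from $Y$. A prime divisor of $S$ is either \emph{fixed}, that is, pulled back from $Y$, or \emph{moving}, that is, dominant over $Y$.

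\begin{lemma}\label{moving}
If $b$ is large, every moving prime divisor $Q$ of $S$ satisfies $\|Q\|\le2\deg Q$.
\end{lemma}

\begin{proof}
The sheaf $T_{\mathcal S/Y}(A_0)$ is globally generated (cf.\ \cite{Vo96}). Differentiating the equation of $Q$ gives a nonzero section of $\sO_Q(Q+A_0)$. Thus $-Q^2\le Q\cdot A_0$. This proves the claim if $\deg Q\ge\deg A_0$. It is also clear if $Q^2\ge0$.

In the remaining case, the class of $Q$ lies in a finite set independent of $b$. For large $b$, the Enriques--Severi lemma shows that all sections of these line bundles on $S$ come from $Y$. As $Q^2<0$ there is only one, so $Q$ is fixed.
\end{proof}

We use two estimates. Let $Y'$ be $Y$ or $S$, of dimension $e$. Suppose that a bundle on $Y'$ has slopes at most $kx$ on $\ell$, where $x>0$. Filtering by the order of vanishing along a general $\ell$ gives the Le Potier--Simpson bound
\begin{equation}\label{lps}
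h^0(Y',\mathcal G)\le\operatorname{rk}\mathcal G\cdot k^e\,\frac{A^e\cdot Y'}{e!}\,(x^e+o(1))
\end{equation}
for every subsheaf $\mathcal G$. Next, let $N'$ be a $\Q$-divisor with $\|N'\|\le C$. Riemann--Roch, Serre duality and \eqref{lps} give
\begin{equation}\label{rr}
(h^0-h^1)\bigl(S,S^kE(kxA+kN')\bigr)\ge R_kk^2\,\frac{A^2\cdot S}{2}\,\bigl(\max(x,0)^2-C|x|-C\bigr)
\end{equation}
for large $k$, uniformly for $x$ in a bounded interval. The same holds for $E^*$.

By \eqref{lps}, \eqref{rr} and Lemma \ref{contract}(1), a bounded multiple $aA$ generates on $S$. This proves the theorem when $n=2$. Let $n\ge3$, and let $N_1$ be given by Lemma \ref{contract}(2) on $S$. Let $N$ be the divisor on $Y$ given by the fixed components of $N_1$. By Lemma \ref{moving},
$$\|N\|\le\|N_1\|+2\deg N_1\le C.$$

\begin{proposition}\label{boot}
There is a constant $\tau_0$ such that, if $\tau\ge\tau_0$ is rational and $\tau A+3N$ generates on $Y$, then so does $\frac\tau2A+3N$.
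\end{proposition}

\begin{proof}
Let $k$ be sufficiently divisible. Put
$$\sB=S^{k-r}E\otimes\det E\,(-3kN),\qquad\sB'=\sB(4kN).$$
We first show that the map
\begin{equation}\label{zero}
H^1(S,\sB(-k\tau A))\to H^1(S,\sB'(-k\tau A))
\end{equation}
is zero. Let $\mathcal J$ be the asymptotic multiplier ideal of $k(\xi+\tau A+3N)$ on $p:\PP(E^*|_S)\to S$. It is trivial over the generic point of each moving curve, because $\tau A+3N$ generates on $Y$. Over the generic point of a fixed curve it contains $\sO(-4kN)$, by the choice of $N_1$, once $\tau\ge3a$. Put
$$\mathcal G=p_*\bigl(\mathcal J\otimes\sO(K_{\PP/S}+k(\xi+\tau A+3N))\bigr).$$
Then $\sB(-k\tau A)\subset\mathcal G^*\subset\sB'(-k\tau A)$. Nadel vanishing gives $H^1(S,K_S\otimes\mathcal G)=0$. The same then holds for $\mathcal G^{**}$, so $H^1(S,\mathcal G^*)=0$. Hence \eqref{zero} is zero, for $S$ and therefore for a general complete intersection surface.

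Put $y=\tau/8$ and $M=k(y+\tau)/b$. Let $\ell_M$ be the subscheme defined by $\mathcal I_\ell^M$. We claim that the image in $\sB'(kyA)$ of any section of $\sB(kyA)$ on $\ell_M$ extends to $Y$. The blow-up $\tilde Y$ of $\ell$, with exceptional divisor $\Lambda$, is a flat family of surfaces $S_t\supset\ell$ over $\PP^{n-2}$. The obstruction lies in $H^1(\tilde Y,\sB'(kyA-M\Lambda))$, and this bundle restricts to $\sB'(-k\tau A)$ on $S_t$. For $\tau\ge\tau_0$ it has negative slopes on $\ell$, so it has no sections on any $S_t$. Therefore its direct image is zero and its first higher direct image is torsion free. So the obstruction is detected on a general $S_t$, where it vanishes by \eqref{zero}.

Let $S_0\supset\ell$ be general, and let $\Sigma$ be defined by $\mathcal I_{S_0}^M$. Sections of $\sB(kyA)$ on $\Sigma$ restrict injectively to $\ell_M$, since the kernel sheaf is filtered by copies of $\sB(-k\tau A)|_{S_0}$. The function $h^0-h^1$ is superadditive in short exact sequences. So \eqref{rr} gives
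\begin{align*}
h^0(Y,\sB'(kyA))&\ge\sum_{j<M}\binom{j+n-3}{n-3}(h^0-h^1)(S_0,\sB(kyA-jB))\\
&\ge R_kk^n\frac{A^n}{n!}\bigl(y^n-C\tau^{n-1}\bigr).
\end{align*}
By \eqref{lps}, these sections span a subsheaf of rank at least $(1-C/\tau)R_k$. The same holds for $E^*$. So $(y+1)A+N$ almost generates if $\tau_0$ is large. Now apply Lemma \ref{contract}(1).
\end{proof}

The divisor $\tau A+3N$ generates for $\tau\gg0$. By Proposition \ref{boot} it generates for some $\tau<\tau_0$. This proves Theorem \ref{sections}.

\section{Proof of Theorem \ref{structure}}\label{s4}

The main step of this section is Proposition \ref{gap}, which says that the cotangent bundle of $Z$ cannot be too close to flat. We then use Theorem \ref{sections} to show that it would be, if $2\nu<\dim Z$.

Let $\zeta$ be a big $\Q$-divisor on a smooth projective variety $P$ of dimension $e$. Let $z$ be a very general point, or equivalently the geometric generic point. Let $B_z(t)$ be the intersection of all $D\in|\zeta|_\Q$ with $\mult_zD\ge t$. Put
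$$\ep_i=\inf\{t\mid B_z(t)\text{ has codimension}<i\text{ at }z\},\qquad\ep_1\ge\dots\ge\ep_e.$$
So $\ep_1$ is the largest multiplicity at $z$, and $\ep_e$ is the moving Seshadri constant, which measures generation of jets. By \cite[Theorem 3.6]{AI20}, $\vol(\zeta)\asymp\prod\ep_i$ with constants depending only on $e$. For a component $V$ of $B_z(t)$ through $z$, the differentiation lemma \cite[Proposition 2.3]{EKL95} gives
\begin{equation}\label{ekl}
\mult_VD\ge\mult_zD-t\qquad(D\in|\zeta|_\Q);
\end{equation}
see also the proof of \cite[Lemma 5.3]{HJL26}.

For $u\in T_zP$, the \emph{width} $w(u)$ is the supremum of $\frac1k\deg_u\operatorname{in}_z(f)$ over nonzero $f\in H^0(k\zeta)$. Here $\deg_u$ is the degree in the direction $u$ of the initial form at $z$. The width is subadditive in $u$ and unchanged by scaling $u$. Widths and minima are monotone and homogeneous in $\zeta$. So, up to a factor $2$, they make sense for real big classes.

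\begin{lemma}\label{width}
We have $\min_{u\ne0}w(u)\le2\ep_e$. There are constants $C,C'$, depending only on $e$, such that the following holds if $\ep_c>C'\ep_{c+1}$.
\begin{enumerate}
\item There is a foliation $\sF$ of codimension $c$ with $w\le C\ep_{c+1}$ on $\sF_z$ and $w\ge\ep_c/C$ off $\sF_z$. Every component of $B_z(2\ep_{c+1})$ through $z$ is tangent to $\sF$.
\item Let $\sN\subset\Omega^1_P$ be its conormal sheaf. Let $\beta$ be a movable curve class with $\mu_{\max,\beta}(\Omega_P^1)\le0$. Then $0\le-\beta\cdot\det\sN\le C\,\beta\cdot\zeta/\ep_c$.
\end{enumerate}
\end{lemma}

\begin{proof}
By \eqref{ekl}, vectors in the tangent cone of $B_z(t)$ at $z$ have width at most $t$. So there is a basis $u_1,\dots,u_e$ with $w(u_i)\le2\ep_i$. Let $\sF_z$ be the span of $u_{c+1},\dots,u_e$. Counting monomials gives $\vol(\zeta)\le e!\prod w(u_i')$ for every basis $(u_i')$. A vector $u\notin\sF_z$ can be exchanged with some $u_j$, $j\le c$. Hence $w(u)\ge\ep_j/C\ge\ep_c/C$. In particular $\sF_z$ is canonical, and defines a saturated subsheaf $\sF\subset T_P$.

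Put $t=2\ep_{c+1}$. Let $V$ be a component of $B_z(t)$ through $z$, and let $y\in V$ be very general. By \eqref{ekl}, $B_y(t)\subset B_z(2t)$. A component of $B_z(2t)$ through $y$ contains $V$, hence $z$, so it has codimension at least $c$. Therefore a component of $B_y(t)$ of codimension $c$ through $y$ is a component of $B_z(2t)$ and contains $V$. Thus $T_yV\subset\sF_y$. Taking $V$ of codimension $c$ shows that $\sF$ is integrable. This proves (1).

Let $\mathcal Q=\sN/\sN'$ be the last Harder--Narasimhan quotient of $\sN$, of slope $-\mu\le0$. Then $\mu_{\max}(\Omega^1/\sN)\le-\beta\cdot\det\sN\le e\mu$. Filter $H^0(k\zeta)\otimes\sO_P$ by the order of vanishing. The graded pieces embed in the sheaves $S^j\Omega^1(k\zeta)$. Refine the filtration by the degree modulo $\sN'$, and then by the degree modulo $\sN$. In codimension one, the new pieces embed in sheaves
$$S^{i_1}\sN'\otimes S^{i_2}\mathcal Q\otimes S^{i_3}(\Omega^1/\sN)(k\zeta).$$
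Their degrees add up to zero. Writing bars for averages weighted by rank, we get
$$0\le k\,\beta\cdot\zeta-\bar i_2\mu+\bar i_3e\mu.$$
By (1), $i_3\le Ck\ep_{c+1}$. The function $(i_2+i_3)/k$ is linear and nonnegative on the Okounkov body of a monomial order refining our filtration. Its maximum is at least $\ep_c/C$ by (1). So its average is asymptotically at least $\ep_c/(C(e+1))$. This proves (2) if $C'$ is large.
\end{proof}

\begin{proposition}\label{gap}
Let $Z$ be a product of varieties $Z_i$ as in Theorem \ref{BB}, and $n=\dim Z$. Let $\Gamma$ be a finite group acting on $Z$, transitively on the factors, and let $g$ be a pseudo-automorphism of $Z$. Let $\beta$ be a linear form on classes of Weil divisors. Assume that $\beta$ is nonnegative on pseudo-effective classes, and positive on the nonzero ones which are invariant under $g$ and $\Gamma$.

Then there is no sequence of $\Gamma$-invariant $\Q$-Cartier divisors $\alpha$ and positive integers $N$ such that:
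\begin{enumerate}
\item[(a)] $\alpha$ dominates a fixed big class, $\beta(\alpha)\le C$ and $g^{\pm1}\alpha\le C\alpha$;
\item[(b)] $N/a\to\infty$, where $a=\vol(\alpha)^{1/n}$;
\item[(c)] $S^k\Omega^1(k\alpha/2N)$ is generically generated on $Z_{\rm reg}$ for sufficiently divisible $k$.
\end{enumerate}
\end{proposition}

\begin{proof}
Suppose that there is one. Let $M$ be $Z$ or $Z\times Z$, of dimension $e$. In the second case, use $\alpha$, $\beta$ and $g$ on both factors, and replace $\Gamma$ by the group generated by $\Gamma^2$ and the exchange. Put
$$P^\circ=\PP(\Omega^1_{M_{\rm reg}}),\qquad\zeta=\alpha+N\xi.$$
Embed $\Omega_Z^{[1]}$ as a saturated subsheaf of a vector bundle. Its saturation on a suitable resolution is a subbundle. Projectivizing gives a smooth compactification $P$ of $P^\circ$ on which the divisors $k\alpha+j\xi$ have the same sections as on $P^\circ$.

We have
\begin{equation}\label{volz}
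\vol(\zeta)\asymp a^eN^{e-1}.
\end{equation}
The lower bound follows from (c). The upper bound is \eqref{lps} on the ample model of $\alpha$, whose cotangent sheaf is semistable of slope zero. By (a) and (c), the minima of $\zeta$ are bounded below, and $g^{\pm1}\zeta\le C\zeta$ on $P^\circ$.

\emph{Claim: the ratios of the minima of $\zeta$ are bounded.}

Otherwise, pass to a subsequence and take the largest $c$ with $\ep_c/\ep_{c+1}\to\infty$. Then $\ep_c\to\infty$, and $\ep_{c+1}=o(N)$ by \eqref{volz}. The foliation $\sF$ of Lemma \ref{width} is characterized by widths. So it is invariant under $g$ and $\Gamma$.

If $\Delta+j\xi$ is effective on $P^\circ$, or is minus the determinant of a subsheaf of $\Omega^1_{P^\circ}$, then a tensor bundle of $M_{\rm reg}$ twisted by $\Delta$ has a nonzero section. So $\Delta$ is pseudo-effective. Extend $\beta$ by zero on $\xi$ and on the boundary of $P^\circ$. It is then a movable class as in Lemma \ref{width}(2). Write $-\det\sN=\Delta+j\xi$. Then $\Delta$ is integral, invariant and pseudo-effective, and $\beta(\Delta)\to0$. Hence $\Delta\equiv0$ for almost all terms of the sequence.

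Let $\hat\sF$ be the preimage of $\sF$ on the total space of $T_{M_{\rm reg}}$. Let $\mathcal U$ be its vertical part, and $\mathcal D$ the saturation of its projection to the pullback of $T_M$. Both are subsheaves of this pullback, so $-\det\mathcal U$ and $-\det\mathcal D$ are pseudo-effective classes on $M$. Their sum, plus the class of the divisor where $\hat\sF\to\mathcal D$ is not onto, is $\Delta\equiv0$. So all three classes are torsion. By Theorem \ref{BB}, $\mathcal U$, $\mathcal D$ and this divisor are invariant under the complexified holonomy group.

This group is a product of groups $SL(U_i)$ or $Sp(U_i)$, acting on the tangent space $\bigoplus U_i$. It has an open orbit whose complement has codimension at least two. So $\hat\sF\to\mathcal D$ is onto in codimension one. Let $v=(v_i)$ be a point of the open orbit. There are three cases.

\emph{Case 1: $\mathcal U_v\not\subset\bigoplus\C v_i$.} Say that $\mathcal U_v$ contains a vector $(u_i)$ with $u_1\notin\C v_1$. Applying the stabilizer of $v_1$ shows that $v_1\in\mathcal U_v$. As $\mathcal U$ is integrable, it is then also invariant under scaling $U_1$. The stabilizer of $v_1$ in this larger group shows that $\mathcal U_v$ contains $U_1$, or at least $v_1^\perp$ in the symplectic case of dimension at least four. The distribution $v_1^\perp$ is not integrable, so $\mathcal U_v\supset U_1$. By $\Gamma$-invariance, $\mathcal U$ contains all vertical vectors. So $\sF$ is the preimage of a parallel $\Gamma$-invariant foliation of $M$. Since $\sF\ne T_P$, that foliation is zero. Thus $\mathcal D=0$, which is excluded in Case 3.

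\emph{Case 2: $\mathcal U_v\subset\bigoplus\C v_i$ and $\mathcal D\ne0$.} The space $\mathcal D_v$ contains a nonzero vector fixed by the unipotent radical of the stabilizer of $v$. So $\mathcal D$ contains a field $\sum c_iv_i$ with constant coefficients, say with $c_1=1$. Lift it to $\hat\sF$, project to the first factor, and fix general values of the other variables. In coordinates $(x,v)$ on the tangent bundle of $(Z_1)_{\rm reg}$, we get a field $v\,\partial_x+\gamma(x,v)\,\partial_v$ modulo $v\,\partial_v$. It is regular in codimension one, so $v\wedge\gamma$ is polynomial in $v$. Its cubic part defines a holomorphic projective connection. Normalizing by the volume form gives a torsion free holomorphic connection with trace free curvature.

The curvature is a holonomy invariant tensor. For $SL(U_1)$ the only trace free one is zero. For $Sp(U_1)$ with $\dim U_1\ge4$ it has the form
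$$R(x,y)z=p\,\omega(x,y)z+q\,(\omega(x,z)y-\omega(y,z)x).$$
The Bianchi identity gives $p=2q$, and the trace gives $p\dim U_1+2q=0$. So the tangent bundle of $(Z_1)_{\rm reg}$ is flat. By \cite{GKP16b}, $Z_1$ is then a quasi-\'etale quotient of an abelian variety. This contradicts its holonomy.

\emph{Case 3: $\mathcal D=0$.} Put $t=2\ep_{c+1}$. The components of $B_z(t)$ through $z$ lie in the fibre of $P^\circ\to M$. Let $k$ be sufficiently divisible, and let $L$ be the free part of $|k\zeta|$ on a resolution. As $t$ exceeds the Seshadri constant, there is a curve $Q\ni z$ with $L\cdot Q<kt\mult_zQ$. It lies in $B_z(t)$, hence in the fibre. By (c), $|k\zeta|$ cuts out the complete system of degree $kN$ on the fibre. So $N<t$, contradicting $t=o(N)$.

This proves the Claim. Write $\zeta_1$ and $\zeta_2$ for $\zeta$ when $M=Z$ and $M=Z\times Z$. By \eqref{volz}, all their minima are comparable to
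$$a(N/a)^{\frac{n-1}{2n-1}}\qquad\text{and}\qquad a(N/a)^{\frac{2n-1}{4n-1}},$$
respectively. Apply Theorem \ref{jets} to the variety $W=P$ of $\zeta_1$, with $L=\alpha$, $S=\xi$ and $q=N$. The bundle over $W\times W$ is birational to the variety of $\zeta_2$, and the two linear series agree. We obtain $t$ comparable to the minima of $\zeta_2$, and an effective divisor on $P^\circ$ of class $2\alpha+(N-nt)\xi$ with multiplicity at least $t$ at $z$. As $t=o(N)$, this class is at most $3\zeta_1$ by (c). So $t\le3\ep_1(\zeta_1)$. This contradicts (b), because $\frac{2n-1}{4n-1}>\frac{n-1}{2n-1}$.
\end{proof}

Now let $X$ be a Calabi--Yau manifold of dimension $d$, and let $\theta$ be an expanding class of $g$. Fix a very ample $H$, and put
$$A_s=H+s\theta\ \ (s\ge1),\qquad\beta=\theta^\nu H^{d-\nu-1},\qquad\Xi=\Xi(g,\theta).$$
Then $A_s^d\asymp s^\nu$, and $CA_s-g^{\pm1}A_s$ is nef. Constants are independent of $s$.

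\begin{lemma}\label{null}
\begin{enumerate}
\item A movable class $x$ with $\beta\cdot x=0$ satisfies $x\le C\theta$.
\item The set $\Xi$ is exceptional. Let $\pi:X\dashrightarrow X_0$ contract it. Then $\beta$ descends to $N^1(X_0)$, and is positive on the nonzero $g$-invariant pseudo-effective classes.
\item For every pseudo-effective $x$ on $X$, $\deg_{A_s}\pi^*\pi_*x\le C\deg_{A_s}x$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (1), note that $\deg_{A_s}x=O(1/s)$ and let $s\to\infty$ in \eqref{siu}. If $x$ is also $g$-periodic, applying $g^{-j}$ gives $x=0$. So $\Xi$ is exceptional.

Let $y$ be an invariant pseudo-effective class on $X_0$ with $\beta\cdot y=0$. The positive part of $\pi^*y$ is unchanged by adding members of $\Xi$. So it is invariant, and hence zero. The components of the negative part of $y$ are periodic and killed by $\beta$. There are no such divisors on $X_0$. This proves (2).

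Let $\beta_1=\theta^{\nu-1}H^{d-\nu}$. If $x$ is movable and $\beta_1\cdot x=0$, then $\deg_{A_s}x=O(s^{-2})$, so $x=0$ by \eqref{siu}. So the prime divisors killed by $\beta_1$ form a $g$-invariant exceptional set, which lies in $\Xi$. Let $\mathcal K$ be the closed cone generated by the prime divisors outside $\Xi$. On $\mathcal K$ we have $\sigma_E=0$ for $E\in\Xi$. Hence $\beta_1$ is positive on $\mathcal K\setminus0$. For a fixed norm and $x\in\mathcal K$ we get $|x|\le Cs\deg_{A_s}x$. Now $\pi^*\pi_*x-x$ is a combination of $\Xi$ with coefficients $O(|x|)$, and the members of $\Xi$ have degree $O(1/s)$. This proves (3).
\end{proof}

By (3) and \eqref{siu}, the widths of $A_s$ and of $\pi_*A_s$ are comparable. Pullback and norm compare them with the widths on the cover of Theorem \ref{BB}. On a product, the width of $\alpha_1\boxplus\alpha_2$ in a direction of the first factor is the width of $\alpha_1$; one sees this by expanding sections in the coordinates of the second factor.

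Assume that the component of $\pi_*\theta$ on $T$ is zero. Write the cover as $Z\times F$, with $Z$ as in Theorem \ref{structure}. We write $x_Z,x_F$ for the components of $\pi_*x$. Let $\sN\subset\Omega^1_X$ be the saturated conormal sheaf of $X\dashrightarrow Z/\Gamma$.

\begin{lemma}\label{split}
The tangent vectors whose width for $A_s$ stays bounded as $s\to\infty$ are exactly those tangent to $F$. The Seshadri constant of $H_Z+s\theta_Z$ on $Z/\Gamma$ tends to infinity. Moreover, $\det\sN$ is numerically a combination of $\Xi$.
\end{lemma}

\begin{proof}
The minima and widths of $A_s$ increase with $s$. By Lemma \ref{width}, the vectors of bounded width form a foliation $\sF$, possibly zero, and the width tends to infinity uniformly off $\sF$. It is $g$-invariant. As $\beta\cdot A_s$ is constant, Lemma \ref{width}(2) shows that $\beta$ kills the determinant of its conormal sheaf. By Lemma \ref{null}(2), this determinant is numerically trivial on $X_0$. Hence $\sF$ is parallel on the cover. It contains $T_F$, since $\theta_F=0$. It contains no factor of $Z$, since the volume of $H_Z+s\theta_Z$ on each factor tends to infinity. So $\sF=T_F$. The statement on Seshadri constants follows from the first assertion of Lemma \ref{width} on $Z$, by taking norms.
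\end{proof}

\begin{lemma}\label{flat}
If $\nu\le d-2$, then $\ch_2(\sN)\cdot\theta^\nu H^{d-\nu-2}\ge0$.
\end{lemma}

\begin{proof}
Put $n=\dim Z$ and $c_i=c_i(\sN)$. Enlarging $H$, we may assume that $\sN(H)$ is globally generated. By Lemma \ref{split} there are ample $\Q$-divisors $D_s$, with $o(1)A_s-D_s$ nef, with the following property. For sufficiently divisible $t$, a subsystem of $|tD_s|$ comes from $Z/\Gamma$, up to a fixed part, and generates $t$-jets at a general point there.

The Taylor expansion then filters a trivial bundle of rank $\binom{t+n}n$ with graded pieces embedded in $S^j\sN(tD_s)$, $j\le t$. Let $S$ be a very general complete intersection surface of any very ample divisors. Then $\sN|_S$ is locally free, and
$$\binom{t+n}n\,h^0(S,tH)\le\sum_{j\le t}h^0\bigl(S,S^j\sN(tH+tD_s)\bigr).$$
The right side counts sections of a nef divisor on $\PP(\sN|_S\oplus\sO_S)$. Letting $t\to\infty$, and writing $x=H+D_s$, we get
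$$\Bigl(c_1^2-c_2+(n+2)c_1x+\tbinom{n+2}2(x^2-H^2)\Bigr)\cdot S\ge0.$$
By continuity we may replace $S$ by $\Theta=\theta^\nu H^{d-\nu-2}$. Now $c_1\Theta\equiv0$, and $D_s\Theta\to0$ because $\theta\Theta\equiv0$. So $c_2\cdot\Theta\le0$, which is the claim.
\end{proof}

\begin{proof}[Proof of Theorem \ref{structure}]
Suppose that $2\nu<n=\dim Z$. Then $\nu\le d-2$. With respect to $A_s$, the sheaf $\sN$ has $\mu_{\max}\le0$ and degree $O(1/s)$. Also $\|c_1(\sN)\|^2=O(1/s)$, and $\ch_2(\sN)A_s^{d-2}\ge-CA_s^d/s$ by Lemma \ref{flat}. Pull $\sN$ back to a blow-up, with centres over a subset of codimension at least three, on which it is locally free modulo torsion. Theorem \ref{sections} applies with $\delta=Cs^{-1/2}$.

Push the resulting divisor and sections to $X_0$, pull them back to the cover, and restrict to a general $Z\times\{f\}$. We get a $\Gamma$-invariant effective $D_Z$ such that $S^k\Omega_Z^1(kD_Z)$ is generically generated. Write $\deg y=\deg_{A_s}\pi^*y$. By Lemma \ref{null}(3), $\deg D_Z\le Cs^{-1/2}$, and $\deg g^{\pm1}y\le C_1\deg y$ for pseudo-effective $y$.

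Replace $g$ by a power which lifts to the cover. Let $N=\lfloor\sqrt s\rfloor$, and let $\alpha$ be a close rational approximation of
$$H_Z+2N\sum_{j\in\Z}(2C_1)^{-|j|}g^jD_Z.$$
Then $\deg\alpha\le C$. Extend $\beta$ to all Weil divisors on $Z$ by the trace. Conditions (a) and (c) of Proposition \ref{gap} hold. By \eqref{siu}, applied to $\pi^*(\alpha+H_F)$, we have $\vol(\alpha)\le Cs^\nu$. Since $\nu/n<1/2$, condition (b) holds too. This contradicts Proposition \ref{gap}.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{s5}

In this section, we fix a Calabi--Yau manifold $X$ and put $V=N^1(X)$. The action of $\Aut(X)/\Aut^0(X)$ on $V$ has finite kernel. For a rational semiample class $m$, possibly zero, let $G_m$ be its stabilizer in the image of $\Aut(X)$. We prove that $G_m$ is finitely presented by descending induction on the Iitaka dimension $\kappa(m)$.

Finite presentation is preserved by extensions and by commensurability. Solvable subgroups of $GL_r(\Z)$ are polycyclic. If no element of $G_m$ has spectral radius greater than one, then $G_m$ is virtually unipotent and we are done. This covers the case where $m$ is big. So assume that there is such an element.

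Let $G\subset G_m$ be a neat subgroup of finite index with connected Zariski closure. Then $G$-periodic classes are $G$-invariant. We shrink $G$ by finite index when needed. We first find expanding classes to which Theorem \ref{structure} applies equivariantly.

An expanding class $\theta$ of $g\in G$ is \emph{proximal} if its eigenvalue is simple on the span of $G\theta$, and larger in modulus than the other eigenvalues there. The next lemma holds on any smooth projective variety on which $G$ acts with positive entropy.

\begin{lemma}\label{prox}
There is $a\in G$ such that both $a$ and $a^{-1}$ have proximal classes.
\end{lemma}

\begin{proof}
Let $\mathbf G$ be the Zariski closure of $G$, and $\mathfrak u$ the Lie algebra of its unipotent radical. By \cite{Be97}, the limit cone of $G$ in the reductive quotient is convex, and its span $\mathfrak a_G$ contains the semisimple part of the split Cartan subalgebra. The directions of loxodromic elements are dense in it. Choose a loxodromic $a$ whose Jordan projection separates all the weights that differ on $\mathfrak a_G$. The element $a^{-1}$ has the same property, so it suffices to treat $a$.

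Let $W$ be a minimal $G$-submodule containing an expanding class of $a$. It is spanned by nef classes. Let $W_1\subset W$ be the sum of the generalized eigenspaces of $a$ of largest modulus $\lambda$, and let $p$ be the spectral projection onto $W_1$. By minimality and the Perron--Frobenius theorem, $W_1\cap\mathfrak uW$ contains no nonzero nef class.

If the maps $a^k/\lambda^k$ were unbounded on $W$, a rescaled limit would preserve nef classes and map $W$ into $W_1\cap\mathfrak uW$. So they are bounded. Then $p$ is a limit of them and preserves nef classes.

For $h\in G$ in the open Bruhat cell of $a$, the map $ph|_{W_1}$ is induced by an element of the centralizer of the hyperbolic part of $a$, with split part in $\mathfrak a_G$. Modulo scalars and the unipotent radical, these elements lie in a compact group. The same limit argument shows that the semigroup generated by these maps is bounded modulo scalars. So it fixes a nef ray $\R_+\theta\subset W_1$. By Zariski density, $p$ maps the span of $G\theta$ onto $\R\theta$. Thus $\theta$ is proximal.
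\end{proof}

We call an expanding class $\theta$ of $g\in G$ \emph{good} if every member of $\Xi(g,\theta)$ is $G$-invariant.

\begin{lemma}\label{good}
Let $\theta$ be a proximal class of $a$ on $X$. The closure of $\R_+G\theta$ contains a good class with the same numerical dimension.
\end{lemma}

\begin{proof}
Write $V=V^+\oplus V^-$, where the eigenvalues of $a$ have modulus $>1$ on $V^+$ and $\le1$ on $V^-$. Choose $b\in G$ with three Zariski open properties:
\begin{itemize}
\item $b\theta$ has a nonzero component along $\theta$;
\item $bV^+\cap V^-=0$;
\item $b$ moves each member of $\Xi(a,\theta)$ which is not $G$-invariant.
\end{itemize}
For large $k$, the element $g_k=ba^k$ has a proximal class $\theta_k$ in the span of $G\theta$, and $\theta_k\to b\theta$. Each of $\theta_k$ and $\theta$ is a limit of multiples of translates of the other. So $\theta_k$ is nef, and has the same numerical dimension $\nu$.

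Suppose that for infinitely many $k$ there is $E_k\in\Xi(g_k,\theta_k)$ which is not $G$-invariant. If one divisor occurs infinitely often, it is fixed by $a$ and by $b$, and it is killed by $(b\theta)^\nu$. So it lies in $\Xi(a,\theta)$, against the choice of $b$.

Otherwise, a subsequence of the normalized classes of the $E_k$ converges to a movable class $x\ne0$. Since $a^kE_k=b^{-1}E_k$, we have $x\in V^-$. Since $x\cdot(b\theta)^\nu\equiv0$, Lemma \ref{null}(1) gives $0\le b^{-1}x\le C\theta$. So $b^{-1}x\in V^+$. This is again a contradiction.
\end{proof}

For a good class, $G$ acts on $X_0$ by pseudo-automorphisms. We distinguish two cases.

\subsection*{The abelian case}

\begin{proposition}\label{ab}
Assume that some good class $\theta$ has a nonzero component on $T$. Then $G$ is finitely presented.
\end{proposition}

\begin{proof}
Embed $V_T=N^1(T)^\Gamma$ in $V$ by pullback. This is $G$-equivariant, because $G$ acts regularly on $T/\Gamma$. Write $x_T\in V_T$ for the component of $\pi_*x$. The class $\theta_T$ is nef on $X$. Indeed, it is nef on an equivariant resolution of $X\dashrightarrow T/\Gamma$, and an expanding class there is a pullback from $X$.

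Let $\kappa=\kappa(m)$. The class $m_T$ is movable, and is at most $m$ plus a combination of $\Xi$. So $m_T\theta^\nu m^\kappa\equiv0$. By Lemma \ref{DS}, and \eqref{siu} for $H+s(\theta+m)$, we get $m_T\le C(\theta+m)$. Applying $g^{-j}$ gives $m_T\le Cm$.

Let $T'$ be the connected kernel of $m_T$. Put $T''=T/T'$ and $V''=N^1(T'')^\Gamma$, and let $\rho:V_T\to N^1(T')$ be the restriction. By the previous paragraph, $V''$ is spanned by divisors which are vertical for the fibration of $m$. So $u+tm$ is effective for $u\in V''$ and $t\gg0$. Also $\rho(\theta_T)\ne0$, since an expanding class is not bounded by $Cm_T$.

Let $P$ be the group of automorphisms of the abelian variety $T$ which commute with $\Gamma$, are trivial on $T''$, and fix the valuations in $\Xi$. There are finitely many crepant valuations, so $P$ is arithmetic. It acts regularly on $X_0$ and birationally on $X$. It fixes $m$ and $H-H_T$.

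Up to isogeny $T=T'\times T''$. A class $u\in V_T$ with $b=\rho(u)$ ample equals $(1,h)^*b$ modulo $V''$, where $h\in\operatorname{Hom}(T'',T')^\Gamma_\R$. Modulo $V''$, this is linear in $b$ and affine in $h$. By reduction theory \cite{PS12, MQ24}, an element of $P$ moves $b$ into a fixed rational polyhedral cone and $h$ into a fixed polytope. So there is a rational polyhedral cone $\Pi\subset V_T$ of effective classes with
\begin{equation}\label{red}
u\in P\,(\Pi+V'')\quad\text{whenever }\rho(u)\text{ is ample}.
\end{equation}
Suppose that $u,B$ are rational and $B+tm_T$ is nef on $T$. Then finitely many elements of $P$ suffice for the whole ray $u+kB$, $k\ge0$, since $b$ runs along a rational ray and $h$ stays bounded.

Let $\mathcal A$ be the set of integral classes $x\in H+V_T$ such that $x+tm$ is ample for $t\gg0$. By \eqref{red} and Dickson's lemma, there are finitely many $x_i\in P\mathcal A$ such that each $x\in\mathcal A$ has a translate $px$ in some $x_i+\Pi+V''$. For $t\gg0$, the classes $px+tm$ then lie in one rational polyhedral cone of effective classes. By Theorem \ref{mmp}(2), only finitely many cones $p\Amp(X)$ occur. So the elements $p$ lie in finitely many cosets of $P\cap G$.

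Put
$$\sC=\{B\in V_T\mid B+tm\text{ is nef and effective for some }t\}.$$
By Theorem \ref{mmp}(2) again, $\mathcal A$ is covered by the $G$-translates of finitely many rational polyhedra whose recession cones lie in $\sC$. Let $\Pi'$ be the sum of these recession cones.

If $H$ is sufficiently ample, $\mathcal A$ contains classes at bounded distance from $H+s\theta_T$ for all $s$. Their volumes on $T'$ are unbounded. Hence $\rho(\Pi')\ne0$. For integral $B\in\sC$, the ray $H+kB$ lies in $\mathcal A$ and needs only finitely many translates. Hence $B\in G\Pi'$. By Theorem \ref{loo}, the image of $G$ acting on the span of $\rho(\sC)$ is finitely presented.

Let $K$ be the kernel of this action. Choose a rational $B\in\sC$ with $\rho(B)$ in the relative interior of $\rho(\sC)$. Put $m'=B+tm$ with $t\gg0$. It is semiample, and $\kappa(m')>\kappa(m)$ because $\rho(B)\ne0$. The class $m'_T$ is ample on a quotient $\bar T$ of $T$ which is preserved by $G$. The group $K$ preserves polarizations on $T''$ and on the image of $T'$ in $\bar T$. So it acts on $N^1(\bar T)^\Gamma$ through a virtually unipotent group. The kernel of the latter action fixes $m'$. Conversely, $G_{m'}$ virtually fixes $m\le Cm'$, and acts on $N^1(\bar T)^\Gamma$ through a finite group. So this kernel is commensurable with $G_{m'}$, which is finitely presented by induction.
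\end{proof}

\subsection*{The non-abelian case}

Assume from now on that every good class has component zero on its factor $T$. Consider all good classes, and all $\Gamma$-orbits of factors $Z_i$ on which they have nonzero components. Let $n$ be the least dimension of the product $Z$ of such an orbit.

For such a $Z$ put $Y=Z/\Gamma$. There is a smooth projective model $\tilde Y$ of $Y$ on which $G$ acts regularly: resolve equivariantly the closure, in the Chow variety of $X$, of the family of fibres of $X\dashrightarrow Y$. We may assume that every prime divisor of $Y$ appears on $\tilde Y$. The divisors exceptional over $Y$ are $G$-periodic. As above, expanding classes on $\tilde Y$ pull back to expanding classes on $X$, with the same numerical dimension.

\begin{lemma}\label{half}
If $\dim Z=n$, every proximal class $\theta$ on $\tilde Y$ has $2\nu(\theta)\ge n$. Moreover, there is a good class whose nonzero components form a single orbit of dimension $n$.
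\end{lemma}

\begin{proof}
Lemma \ref{good} gives a good class $\theta_1$, pulled back from $\tilde Y$, with $\nu(\theta_1)=\nu(\theta)$. The widths of $H+s\theta_1$ along the fibres of $X\dashrightarrow Y$ are bounded. By Lemma \ref{split}, the product $Z_1$ attached to $\theta_1$ has dimension at most $n$. By minimality it is a single orbit of dimension $n$. Apply Theorem \ref{structure}. Proximal classes exist by Lemma \ref{prox}, so the last assertion follows too.
\end{proof}

Fix a good class as in the last assertion, with its $\Xi$, $\pi$, $Z\times F$, $Y$ and $\tilde Y$. The members of $\Xi$ are then vertical over $Y$.

Let $a\in G$ and $a^{-1}$ have proximal classes $\theta$ and $\theta'$ on $\tilde Y$. By Lemmas \ref{half} and \ref{DS}, both have numerical dimension $\nu=n/2$, and $\theta^\nu\theta'^\nu>0$. So $B_0=\theta+\theta'$ is nef and big, and the two eigenvalues of $a$ are $\lambda^{\pm1}$. In particular, $B_0^{n-1}$ kills every $a$-periodic class.

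Let $\Xi_Y$ be the finite set of prime divisors killed by $B_0^{n-1}$. These are the divisors in the augmented base locus of $B_0$, and they are $a$-invariant. We may assume that they are $G$-invariant. Indeed, replace $a$ by $a^kba^k$ with $k\gg0$, where $b$ is general and moves the members which are not $G$-invariant. The new $B_0$ is close to the old one. So the new $\Xi_Y$ is contained in the old one, and its members are fixed by $b$.

Put $U=N^1(\tilde Y)/\langle\Xi_Y\rangle$. Let $\bar G$ be the image of $G$ in $GL(U)$, and let $\mathbf L$ be its Zariski closure.

\begin{lemma}\label{rank}
The seminorm $\|\cdot\|_{B_0}$ induces a norm on $U$. If $\bar G$ is not virtually solvable, then $\mathbf L(\R)$ is isogenous to the product of a compact group and a simple group of real rank one.
\end{lemma}

\begin{proof}
The seminorm vanishes on $\Xi_Y$. Indeed, let $E\in\Xi_Y$. By invariance, $E^2B_0^{n-2}$ is a multiple of $E^2(\theta\theta')^{\nu-1}$, and we distinguish two kinds of divisors. Let $\Xi_Y'$ be the set of those $E$ with $E\cdot B_0^{n-2}\equiv0$; the seminorm vanishes on these. \emph{From now on we replace $\Xi_Y$ by $\Xi_Y'$ in the definitions of $U$, $\bar G$ and $\mathbf L$, and the lemma refers to this choice.} The other divisors killed by $B_0^{n-1}$ remain in $U$, as $G$-invariant vectors.

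Suppose that $\|v\|_{B_0}=0$. By Theorem \ref{sections} for line bundles, $v$ is a limit of differences of effective classes whose $B_0$-degrees tend to zero. As in Lemma \ref{null}(3), this degree is positive on the closed cone generated by the prime divisors which $B_0^{n-1}$ does not kill. So $v=v_+-v_-$, where $v_\pm$ are effective, have no common component, and are killed by $B_0^{n-1}$. By the Hodge index theorem $v_\pm^2B_0^{n-2}\le0$, while $v_+v_-B_0^{n-2}\ge0$. As $v^2B_0^{n-2}=0$, all three numbers vanish. The Hodge index theorem then gives $v_\pm B_0^{n-2}\equiv0$. Thus $v\in\langle\Xi'_Y\rangle$. This proves the first assertion. In particular, the stabilizer of $B_0$ in the Zariski closure of $G$ has compact image in $\mathbf L(\R)$.

Grade by the moduli $\lambda^w$ of the eigenvalues of $a$. The class $B_0^{n-1}$ has weights $\pm1$, and $B_0^{n-2}$ has weights in $\{0,\pm2\}$. A complex eigenvector $v\neq0$ in $U$ has $vB_0^{n-1}\ne0$ or $v\bar vB_0^{n-2}\ne0$. So all weights on $N^1(\tilde Y)$ are $0$ or $\pm1$.

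Let $\eta$ be an element of the Lie algebra of weight $-2$. Then $\exp(t\eta)B_0=B_0+t\eta\theta$ has constant top self-intersection. Hence $\|\eta\theta\|_{B_0}=0$, and so $\eta\theta=0$ by its weight. Thus $\eta$ is nilpotent and fixes $B_0$, so it is zero on $U$. Weight $2$ is treated in the same way. Therefore the Lie algebra of $\mathbf L$ has weights $0,\pm1$.

The part of weight zero preserves the lines of $\theta$ and $\theta'$, by proximality. It acts on them by opposite characters. So it is the sum of a compact algebra and the line defining the grading. Hence $\mathbf L$ has real rank one, and its unipotent radical has no weight zero. If $\bar G$ is not virtually solvable, there are restricted roots $\pm1$. A module for them with weights only $\pm1$ is zero. So the unipotent radical is trivial.
\end{proof}

Let $\sC_Y\subset V$ be the cone of effective classes which are vertical over $Y$, and let $V_Y$ be its span. Then $V=V_Y\oplus\pi^*V_F$, where $V_F=N^1(F)^\Gamma$. Pullbacks of big classes on $\tilde Y$ lie in the interior of $\sC_Y$. The stabilizer in $G$ of an interior point acts on $V_Y$ through a finite group. So $\bar G$ and the image of $G$ on $V_Y$ agree up to finite kernels. Also $m_Z=0$: its positive part on $\tilde Y$ is invariant and movable, and is killed by $B_0^{n-1}$.

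Let $\mathcal H$ be the set of classes $B=t_1g_1\theta+t_2g_2\theta'$ on $\tilde Y$ with $g_i\in G$, $t_i>0$ and $B^n=B_0^n$. They are nef on $\tilde Y$ and on $X$. Call $B\in\mathcal H$ \emph{$c$-thick} if the lattice of $U$ has a basis of vectors of norm $\|\cdot\|_B$ at most $c$.

\begin{proposition}\label{thick}
For each $c$, the $c$-thick classes lie in the $G$-translates of a bounded set.
\end{proposition}

\begin{proof}
Constants now depend on $c$, but not on $B$. Apply Theorem \ref{sections} to line bundles $v_i$ representing the basis. We get an effective class $D$ with $\pm v_i\le D$ and $\deg_BD\le C$. Round $B+(\dim U)D$ upwards, using the $v_i$ and the members of $\Xi'_Y$. This gives an integral class $D'\ge B$ with $\deg_BD'\le C$.

Let $P_Y\in V_Y$ be the pullback of the moving part of the linear series of $D'$ on $Y$. Divisors exceptional over $Y$ have $B$-degree zero. So by \eqref{siu}, the volume of $D'$ on $Y$ is bounded, and
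\begin{equation}\label{PY}
B\le P_Y\le CB.
\end{equation}

Let $M_F$ be the pullback of a very ample class on $F/\Gamma$. A fixed multiple of $\pi^*(D'_Z+M_F)$ is integral and big on $X$, and its volume is bounded. By Theorem \ref{fin}, some $\varphi_B\in\Bir(X)$ carries its polarized ample model to one of finitely many. Then the following data also take finitely many values.
\begin{itemize}
\item The divisors $\varphi_BE$ for $E\in\Xi$, because they are contracted by that model.
\item The restriction of $\varphi_B$ to $\pi^*V_F$, because $M_F$ is bounded by the polarization and a basis of $\pi^*V_F$ lies between $\pm CM_F$.
\end{itemize}

Fix one value of all these data, and a class $B_1$ which has it. For any other such $B$ put $\psi=\varphi_{B_1}^{-1}\varphi_B$. Then $\psi$ fixes $\Xi$ and $\pi^*V_F$ pointwise, so it fixes $m$. It carries the class $P_Y$ of $B$ to that of $B_1$. So it preserves $V_Y$. By \eqref{PY}, the classes $\psi B$ lie in a compact subset of the interior of a rational polyhedral cone $\Pi_Y\subset\sC_Y$.

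Write $H=\pi^*H_F+H_Y$ with $H_Y\in V_Y$. The class $H+sB$ is ample. For $s\gg0$,
$$\psi(H+sB)=\pi^*H_F+s\bigl(\psi B+s^{-1}\psi H_Y\bigr)\in\pi^*H_F+\Pi_Y.$$
By Theorem \ref{mmp}(2), only finitely many cones $\psi\Amp(X)$ occur. So the maps $\psi$ lie in finitely many cosets of $G$. As the classes $\psi B$ are bounded, the result follows.
\end{proof}

\begin{proposition}\label{nonab}
In the non-abelian case, $G$ is finitely presented.
\end{proposition}

\begin{proof}
We first treat $\bar G$, which we may assume is not virtually solvable. By Lemma \ref{rank}, it is a subgroup of the lattice $\mathbf L(\Z)$ acting on a symmetric space $\mathbb H$ of rank one. Choose an $\mathbf L(\Z)$-invariant system of disjoint horoballs with cocompact complement $\mathbb H^\circ$.

The classes $B\in\mathcal H$ have the form $\gamma B_0$ with $\gamma\in\mathbf L(\R)$, and $\|v\|_B=\|\gamma^{-1}v\|_{B_0}$. They correspond to the points of the geodesics joining the $\bar G$-orbits of the two fixed points of $a$. These geodesics are dense among those joining two limit points of $\bar G$. Points within distance one of $\mathbb H^\circ$ give $c$-thick classes, for a fixed $c$. If $B$ stays bounded, then so does $\gamma$. Hence, by Proposition \ref{thick}, the points of $\mathbb H^\circ$ on geodesics between limit points form a bounded set modulo $\bar G$.

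A limit point which is not the centre of one of our horoballs is therefore conical. Let $p$ be a limit point which is such a centre. The geodesics from $p$ to the other limit points cross its horosphere inside $\mathbb H^\circ$. Only finitely many horoballs meet a bounded set. So the stabilizer of $p$ acts cocompactly on the other limit points, and $p$ is a bounded parabolic point. Thus $\bar G$ is geometrically finite, hence finitely presented \cite{Bo95}. So is the image of $G$ on $V_Y$.

The class $B_0$ is nef on $X$ and interior to $\sC_Y$. By Theorem \ref{mmp}(2), there is a rational semiample class $B'$ in the interior of $\sC_Y$. Put $m'=m+B'$. The kernel of $G$ on $V_Y$ is commensurable with $G_{m'}$. It has infinite index in $G$, so $\kappa(m')>\kappa(m)$. By induction it is finitely presented, and hence so is $G$.
\end{proof}

Good classes exist by Lemmas \ref{prox} and \ref{good}. So Propositions \ref{ab} and \ref{nonab} complete the induction. The stabilizer of a real semiample class is commensurable with that of a rational one defining the same fibration. Taking $m=0$ gives the whole group. This completes the proof of Theorem \ref{main}.

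\end{document}
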